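# Stable actions of amenable groups are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Downarowicz, Weiss, Więcek and Zhang proved that a subshift with specification over an amenable group is universal if it contains a free point. We replace the subshift by an arbitrary compact metric space, and specification by a weaker stability property. We show that a stable action is universal if and only if it is faithful on its measure center. In that case it is almost Borel universal, and embeddings are generic. The theorem applies, in particular, to homeomorphisms with almost specification and to block gluing subshifts. It also implies that every algebraic $\mathbb Z^k$-action of positive entropy is almost Borel universal.

## 1. Introduction

Throughout, $G$ is a countably infinite amenable group. A *system* is a continuous action of $G$ on a nonempty compact metrizable space. Every standard Borel $G$-space embeds equivariantly in $[0,1]^G$, so we regard probability-preserving actions as invariant measures on systems.

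Fix a system $X$ with a metric $d\le1$, and let $\mathcal M(X)$ be its space of invariant probability measures. The *measure center* $X_0$ is the closure of the union of their supports. Call an ergodic action $(Y,\nu)$ *subcritical* if $h(\nu)<h_{\rm top}(X)$ or $h_{\rm top}(X)=\infty$.

A system $X$ of positive entropy is:

* *universal* if every free subcritical ergodic action is isomorphic to $(X,\mu)$ for some $\mu\in\mathcal M(X)$;
* *almost Borel universal* if the following holds. Let $Y'$ be a free standard Borel $G$-space whose ergodic invariant probability measures are all subcritical. Then there are an invariant Borel set $Y_0\subset Y'$, of full measure for every invariant probability measure, and an injective equivariant Borel map $Y_0\to X$.

### Previous results

Universality originates in Krieger's generator theorem [Kr], and its almost Borel form is due to Hochman [H].

For $\mathbb Z$, Quas and Soo [QS] proved universality under non-uniform specification (gluing with sublinear gaps), asymptotic entropy expansiveness and the small boundary property. Burguet [B] and Chandgotia–Meyerovitch [CM] removed the last two hypotheses and obtained almost Borel universality. The paper [CM] treats $\mathbb Z^k$ and gives a further criterion, which covers 3-colorings and domino tilings.

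For general amenable groups, the best result I know is that of Downarowicz, Weiss, Więcek and Zhang [DWWZ]: *a finite-alphabet subshift with specification that contains a free point is universal.*

For non-symbolic actions, Liu–Chen–Zhou [LCZ] realize every intermediate entropy *value* by an ergodic measure under specification. Zhang–Ren [ZR] do so under an approximate product property. Both papers assume asymptotic entropy expansiveness.

### New results

For an invariant measure $\nu$ on a system $Y$, let $J(\nu)$ be the compact convex set of $\lambda\in\mathcal M(Y\times X)$ with first marginal $\nu$. Write $\lambda_X$ for the second marginal.

**Definition.** $X$ is *stable* if for every $\varepsilon>0$ there are a finite $K\subset G$ and $\delta>0$ with the following property. If $(Y,\nu)$ is ergodic and $\psi:Y\to X$ is a Borel map with
$$\nu\{y:\psi(ky)\ne k\psi(y)\}<\delta\qquad(k\in K),$$
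then some $\lambda\in J(\nu)$ satisfies $\int d(\psi(y),x)\,d\lambda<\varepsilon$.

This property does not depend on the choice of metric. It is modeled on Austin's $\bar d$-stability of $\mathbb Z$-subshifts [A, CKKK].

**Theorem A.** *For a stable system $X$ the following are equivalent:*

1. *$G$ acts faithfully on $X_0$;*
2. *$X$ is universal;*
3. *$X$ is almost Borel universal.*

*The embedding in (3) can be chosen to send every invariant probability measure to a measure with support $X_0$. If $|X_0|>1$, the kernel of the action on $X_0$ is finite, so (1) is then automatic when $G$ has no nontrivial finite normal subgroup.*

For subcritical $\nu$, put
$$J^+(\nu)=\begin{cases}\{\lambda\in J(\nu):h(\lambda_X)>h(\nu)\}&\text{if }h_{\rm top}(X)<\infty,\\ J(\nu)&\text{if }h_{\rm top}(X)=\infty.\end{cases}$$

**Theorem B.** *Let $X$ be stable and faithful on $X_0$. Let $\nu$ be free, ergodic and subcritical. The joinings that are graphs of isomorphisms onto measures with support $X_0$ are residual in $\overline{J^+(\nu)}$.*

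The properties in the next statement are recalled in Section 7.

**Corollary C.**

1. *An action with specification on any compact metric space is almost Borel universal if and only if it is faithful. The embedded measures can be taken fully supported. For the approximate product property of [ZR], the same holds with faithfulness and support referring to $X_0$.*
2. *The following are almost Borel universal when they have positive entropy: homeomorphisms with almost specification, $\bar d$-stable $\mathbb Z$-subshifts, and block gluing $\mathbb Z^k$-subshifts.*
3. *Every positive-entropy action of $\mathbb Z^k$ by automorphisms of a compact metrizable abelian group is almost Borel universal. So is every faithful action of $G$ by automorphisms of a compact metrizable group whose Haar measure is a factor of a Bernoulli shift.*
4. *In any stable system, for $0\le a<h_{\rm top}(X)$, the ergodic measures of entropy $a$ are dense in $\{\mu:h(\mu)\ge a\}$.*

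Part 1 contains the theorem of [DWWZ], and its conclusion is stronger even for subshifts. To my knowledge, part 2 is new already for $\mathbb Z$, and part 3 for $\mathbb Z^2$. Almost specification here means tracing with mistakes, which does not imply gluing with sublinear gaps [KOR]. Part 4 removes the expansiveness hypothesis from the realization of entropies in $[0,h_{\rm top})$ in [LCZ, ZR].

We also recover almost Borel universality under non-uniform specification. We do not claim to subsume the general criterion of [CM].

**Method.** We use the Burton–Rothstein category method for joinings (see [BKS, QS]). Working in the closure of $J^+(\nu)$ removes the need for upper semicontinuity of entropy. As in [CM], we construct approximate embeddings that tolerate perturbations. Ours come from Shannon's random coding argument. The random code synchronizes itself, so no markers are needed, and we test decodability using self-joinings.

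## 2. Preliminaries

A nonempty finite set $F\subset G$ is *$(K,\delta)$-invariant* if fewer than $\delta|F|$ elements $g\in F$ satisfy $Kg\not\subset F$. This is preserved by right translation, and for $\delta\le1$ it forces $|F|\ge|K|$. Limits in $F$ are taken as $F$ becomes more and more invariant.

A *partition* is a Borel map $P$ into a finite set, and $P^F(y)=(P(gy))_{g\in F}$. We use the mean ergodic theorem and the basic entropy theory in [KL]: affinity, the variational principle, and
$$h(\nu,P)=\lim_F\frac{H(P^F)}{|F|}=\inf_F\frac{H(P^F)}{|F|},\qquad h(\nu,P)\le h(\nu,R)+H(P\mid R).$$
Logarithms are natural, and $\mathsf H$ is the binary entropy function.

A *castle* in $(Y,\nu)$ consists of a finite family $\mathcal F$ of distinct nonempty finite subsets of $G$, called *shapes*, and Borel sets $B_F$ such that the sets $gB_F$ ($F\in\mathcal F$, $g\in F$) are pairwise disjoint. Its *mass* is $\sum_F|F|\nu(B_F)$.

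We use three classical theorems.

**(SM)** *Shannon–McMillan theorem* [Ki]. For any probability-preserving action, ergodic or not, and any partition $P$, the functions $y\mapsto-|F|^{-1}\log\nu(P^F=P^F(y))$ converge in $L^1$ to an invariant function with integral $h(\nu,P)$.

**(OW)** *Quasitower theorem* [OW; KL, Chapter 4]. For each $\beta\in(0,1/2)$ there is $r\in\mathbb N$ with the following property. For every free probability-preserving action and every finite $K$, there are $(K,\beta)$-invariant sets $E_1,\dots,E_r$ and a castle of mass at least $1-\beta$, each of whose shapes is a subset of some $E_j$ with at least $(1-\beta)|E_j|$ elements.

**(T)** *Quasitiling theorem* [OW, DHZ]. Given $K$ and $\delta$, there is a finite $K'$ such that every sufficiently invariant $F$ can be partitioned into sets $T$ with $TT^{-1}\subset K'$, of which the $(K,\delta)$-invariant ones cover at least $(1-\delta)|F|$ points.

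**Lemma 1.** *For finite $K$ and $\delta,c>0$, every free probability-preserving action has a castle of mass greater than $1-\delta$, with $(K,\delta)$-invariant shapes, such that $\sum_{F\in\mathcal F}|F|^2e^{-c|F|}<\delta$.*

*Proof.* Choose $\beta\in(0,1/2)$ with $2(|K|+1)\beta<\delta$ and $\mathsf H(\beta)<c/4$. Apply (OW) with a large set $K'\supset K$. The resulting shapes are $(K,\delta)$-invariant.

Each $E_j$ has at most $e^{\mathsf H(\beta)|E_j|}$ subsets of the permitted size, so the sum is at most $\sum_{j\le r}|E_j|^2e^{-c|E_j|/4}$. Since $r$ is fixed and $|E_j|\ge|K'|$, this is less than $\delta$ when $K'$ is large. ∎

**Lemma 2.** *On the invariant measures of any system, entropy is the supremum of a sequence of upper semicontinuous functions. In particular, it is Borel and each set $\{h>a\}$ is $\sigma$-compact.*

*Proof.* Let $h_n(\mu)$ be the infimum of $h(\mu,R)$ over partitions whose atoms have diameter less than $1/n$. Let $h_n^*\ge h_n$ be its upper semicontinuous envelope. Any sequence of partitions with diameters tending to zero computes the entropy, so $h_n\to h$.

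Given $\mu$, choose such a partition $R$ with $\mu$-null boundaries. By the infimum formula, $h(\cdot,R)$ is upper semicontinuous at $\mu$. Hence $h_n^*(\mu)\le h(\mu,R)\le h(\mu)$, and $h=\sup_nh_n^*$. ∎

## 3. A reference measure

Let $N$ be the kernel of the action on $X_0$.

**Lemma 3.** *Suppose $X$ is stable and $|X_0|>1$. Then $N$ is finite. Moreover, there are $\sigma>0$ and $\mu_0\in\mathcal M(X)$, with support $X_0$ and positive entropy, such that*
$$\int d(x,z)\,d\mu_0(x)\ge\sigma\quad(z\in X),\qquad\int d(x,gx)\,d\mu_0(x)\ge\sigma\quad(g\notin N).\tag{1}$$
*If $h_{\rm top}(X)=\infty$, we may take $h(\mu_0)=\infty$.*

*Proof.* A countable convex combination gives $\mu_1\in\mathcal M(X)$ with support $X_0$. Put $c=\min_z\int d(x,z)\,d\mu_1>0$.

Let $(Y,\nu)$ be the Bernoulli shift with base $([0,1]\times X,\mathrm{Leb}\times\mu_1)$. Write $y=(t_a,\xi_a)_{a\in G}$, with $(gy)_a=y_{ag}$. For a nonempty finite $E\subset G$, define $\psi(y)=a^{-1}\xi_a$, where $a$ minimizes $t_a$ over $E$. Then $\psi$ has law $\mu_1$, and
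$$\psi(gy)=gb^{-1}\xi_b,\quad\text{where $b$ minimizes $t_b$ over }Eg.$$
Thus $\psi(ky)=k\psi(y)$ with probability at least $|E\cap Ek|/|E\cup Ek|$. If $E^{-1}$ is sufficiently invariant, stability gives $\lambda\in J(\nu)$ with $\int d(\psi(y),x)\,d\lambda<c/4$. Let $\mu_2=\lambda_X$.

For $g\notin E^{-1}E$, the variables $\psi(y)$ and $\psi(gy)$ are independent, so their mean distance is at least $c$. The triangle inequality gives $\int d(x,gx)\,d\mu_2\ge c/2$. In particular $N\subset E^{-1}E$. For each of the finitely many $g\in E^{-1}E\setminus N$, we have $\int d(x,gx)\,d\mu_1>0$. So $\mu_0=(\mu_1+\mu_2)/2$ satisfies (1) for some $\sigma>0$.

Suppose that $h(\mu_2)=0$. Let $R$ be a partition of $X$ and put $P=R\circ\psi$. Each finite $F$ contains a set $V$ with $|V|\ge|F|/|E|^2$ such that the sets $Ev$, $v\in V$, are disjoint. Under $\lambda$,
$$|V|H(P)=H(P^V)\le H(R^F)+|V|H(P\mid R).$$
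Dividing by $|V|$ and passing to the limit shows that $P$ and $R$ are independent. As $R$ was arbitrary, $\psi(y)$ and $x$ are independent. Their mean distance is then at least $c$, a contradiction. Hence $h(\mu_0)>0$.

If $h_{\rm top}(X)=\infty$, average $\mu_0$ with $\sum_{n\ge1}2^{-n}\mu^{(n)}$, where $h(\mu^{(n)})\ge4^n$, and halve $\sigma$. ∎

In Sections 4 and 5, $X$ is stable, $N$ is trivial, and $\mu_0,\sigma$ are as in Lemma 3.

## 4. The coding lemma

**Lemma 4.** *Let $(Y,\nu)$ be free and ergodic. Let $\lambda\in J(\nu)$ satisfy $\lambda\ge t(\nu\times\mu_0)$ for some $t>0$. Let $Q:Y\to A$ be a partition with $h(\nu,Q)<h(\lambda_X)$.*

*There is $\gamma\in(0,1)$ such that, for every $\varepsilon>0$, every finite $K\subset G$ and every finite family $\mathcal U$ of Borel functions $A\times X\to[0,1]$, some Borel map $\psi:Y\to X$ satisfies:*

**(a)** *$\nu\{y:\psi(ky)\ne k\psi(y)\}<\varepsilon$ for $k\in K$.*

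**(b)** *$\left|\int u(Q(y),\psi(y))\,d\nu-\int u(Q(y),x)\,d\lambda\right|<\varepsilon$ for $u\in\mathcal U$.*

**(c)** *For every invariant measure $\kappa$ on $Y\times Y$ with both marginals $\nu$,*
$$\kappa\{Q(y)\ne Q(y')\}\le\varepsilon+\gamma^{-1}\int d(\psi(y),\psi(y'))\,d\kappa.$$

It is essential that $\gamma$ is chosen before $K$ and $\varepsilon$.

*Proof.* **Step 1: constants.** Put $\mu=\lambda_X$ and $h=h(\nu,Q)$. Choose a partition $R:X\to C$ with $h(\mu,R)=h+4\eta$ for some $\eta>0$. Choose $\theta\in(0,1/10)$ with
$$\mathsf H(5\theta)+5\theta\log|C|<\eta.\tag{2}$$
By regularity of $\mu$, there are a compact $L\subset X$ with $\mu(L)>1-\theta$ and $r\in(0,1)$ such that points of $L$ at distance less than $r$ have the same $R$-value. Set
$$\gamma=\min\{r\theta/2,\ t\sigma/16\}.$$

Now let $\varepsilon,K,\mathcal U$ be given, and put $\alpha=\min\{\theta,\ \varepsilon/4,\ \eta/(1+\log|A|)\}$.

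Let $\mathcal L$ be the following finite list of families $\Phi=(\Phi_S)$ of nonnegative functions on $Y\times X$, indexed by finite $S\subset G$:

* $I^Q_S(y)=-\log\nu(Q^S=Q^S(y))$;
* $I^R_S(x)=-\log\mu(R^S=R^S(x))$;
* the sums $\sum_{g\in S}\varphi(gy,gx)$, where $\varphi$ is $1$, or $1_{X\setminus L}(x)$, or $u(Q(y),x)$ with $u\in\mathcal U$.

Each $\Phi_S$ is essentially bounded, and $\Phi_{Sg}=\Phi_S\circ g$. By (SM) and the mean ergodic theorem, $\Phi_S/|S|$ converges in $L^1(\lambda)$ to an invariant function. Denote its integral by $\bar\Phi$.

The conditional expectation of this limit given $y$ is invariant. Since $\nu$ is ergodic, it equals $\bar\Phi$. Consequently the functions
$$\operatorname{err}_S(y)=\sum_{\Phi\in\mathcal L}\Big|\mathbb E_\lambda[\Phi_S\mid Q^S](y)-\bar\Phi|S|\Big|$$
satisfy $\|\operatorname{err}_S\|_1/|S|\to0$. They also satisfy $\operatorname{err}_{Sg}(y)=\operatorname{err}_S(gy)$. Put
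$$M=\sum_{\Phi\in\mathcal L}\bar\Phi,\qquad\delta=\frac{\alpha^2}{2M+5}.$$

**Step 2: two scales.** Choose a castle $(D_S)_{S\in\mathcal S}$ in $Y$ of mass greater than $1-\delta$, whose shapes are $(K,\delta)$-invariant and satisfy $\|\operatorname{err}_S\|_1<\delta|S|$. Let $\ell$ bound $\|\Phi_S\|_\infty$ for all $\Phi\in\mathcal L$ and $S\in\mathcal S$. In particular $|S|\le\ell$. Put
$$c=\min\{\eta,\ 2\gamma^2/\ell\},\qquad W=\bigcup_{S\in\mathcal S}SS^{-1}.$$
By Lemma 1, choose a second castle $(B_F)_{F\in\mathcal F}$ of mass greater than $1-\delta$, with $(W,\delta)$-invariant shapes, such that
$$|\mathcal L|\,\ell\,|F|^{-1/2}<\delta\quad(F\in\mathcal F),\qquad\sum_{F\in\mathcal F}|F|^2e^{-c|F|}<\delta.\tag{3}$$

For $z\in Y$, the sets $Sg$ with $S\in\mathcal S$ and $gz\in D_S$ are pairwise disjoint. Call them *tiles*. Let $\mathcal T_F$ be the family of tiles contained in $F$, and let $F^\circ$ be its union. We choose $z$ by averaging over $\nu$.

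Each $g\in F$ with $Wg\subset F$ belongs to $F^\circ$ with probability greater than $1-\delta$. So the mean of $|F\setminus F^\circ|$ is at most $2\delta|F|$.

The mean of $\sum_F\int_{B_F}\sum_{T\in\mathcal T_F}\operatorname{err}_T\,d\nu$ is
$$\sum_S\nu(D_S)\sum_F\ \sum_{g:\,Sg\subset F}\int_{gB_F}\operatorname{err}_S\,d\nu\ \le\ \sum_S\nu(D_S)\|\operatorname{err}_S\|_1\ \le\ \delta.$$
Here, for fixed $S$, the sets $gB_F$ are disjoint, because any fixed $s\in S$ maps them to distinct levels of the second castle.

We can therefore fix $z$, and with it the families $\mathcal T_F$, so that
$$\sum_F\int_{B_F}\Big(M|F\setminus F^\circ|+\sum_{T\in\mathcal T_F}\operatorname{err}_T\Big)d\nu\le(2M+1)\delta.\tag{4}$$

**Step 3: the random code.** A *column* is a pair $i=(F,a)$, with $F\in\mathcal F$ and $a\in A^F$, for which $B_i=B_F\cap\{Q^F=a\}$ has positive measure. Its mass is $m_i=|F|\nu(B_i)$.

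Independently for every column $i=(F,a)$ and every $T\in\mathcal T_F$, sample
$$\omega_{i,T}=(y_{i,T},\xi_{i,T})\quad\text{with law}\quad\lambda(\,\cdot\mid Q^T(y)=a|_T).$$
The law of $\xi_{i,T}$ dominates $t\mu_0$.

Fix $x_*\in X$. Define the *codeword* $w_i:F\to X$ by $w_i(g)=g\xi_{i,T}$ for $g\in T\in\mathcal T_F$, and by $w_i(g)=x_*$ for $g\notin F^\circ$. Set
$$\psi(gb)=w_i(g)\qquad(b\in B_i,\ g\in F),$$
and set $\psi=x_*$ elsewhere.

Call $i$ *good* if
$$\Big|\sum_{T\in\mathcal T_F}\Phi_T(\omega_{i,T})-\bar\Phi|F|\Big|\le\alpha|F|\qquad\text{for all }\Phi\in\mathcal L.\tag{5}$$
Each sum over $T$ has standard deviation at most $\ell\sqrt{|F|}$. Hence, for any $b\in B_i$, the expectations of the left sides of (5) add up to at most
$$|\mathcal L|\,\ell\sqrt{|F|}+\sum_{T\in\mathcal T_F}\operatorname{err}_T(b)+M|F\setminus F^\circ|.$$
Markov's inequality, (3) and (4) now give
$$\mathbb E\sum_{i\text{ not good}}m_i\le(2M+2)\delta/\alpha.\tag{6}$$

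For $a\in A^F$, write $p(a)=\prod_{T\in\mathcal T_F}\nu(Q^T=a|_T)$. A good column $i=(F,a)$, with $\xi_T=\xi_{i,T}$, satisfies
$$|F\setminus F^\circ|\le\alpha|F|,\qquad p(a)\ge e^{-(h+\alpha)|F|},\tag{7}$$
$$\sum_TI^R_T(\xi_T)\ge(h+3\eta)|F|,\qquad\sum_T\#\{g\in T:g\xi_T\notin L\}\le2\theta|F|.\tag{8}$$

**Step 4: false matches.** Say that a column $i$ of shape $F$ *matches* $y\in Y$ if
$$\sum_{g\in F}d(w_i(g),\psi(gy))\le\gamma|F|.$$
Let $Z_F$ be the random set of points $y$ matched by some good column $i$ of shape $F$ with $y\notin B_i$. We claim that, for every $y$ and $F$,
$$\mathbb P(y\in Z_F)\le2|F|e^{-c|F|}.\tag{9}$$

Fix $y$ and $F$. We may assume $|F\setminus F^\circ|\le\alpha|F|$, since otherwise no column of shape $F$ is good. Call a column $j$, of any shape $F'$, *visited* if $Fy$ meets $F'B_j$. The set of visited columns is not random and has at most $|F|$ members.

*Unvisited columns.* Condition on the samples of all visited columns. This fixes $v(g)=\psi(gy)$ for $g\in F$. Let $\Xi\subset X^{\mathcal T_F}$ consist of the tuples $(\xi_T)$ that satisfy (8) and
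$$\sum_T\sum_{g\in T}d(g\xi_T,v(g))\le\gamma|F|.$$
The *name* of a tuple is the word $(R(g\xi_T))_{g\in T\in\mathcal T_F}$.

By the choice of $L$ and $r$, the names of two members of $\Xi$ differ in at most $(4\theta+2\gamma/r)|F|\le5\theta|F|$ places. By (2), at most $e^{\eta|F|}$ names occur. By (8), each of them has probability at most $e^{-(h+3\eta)|F|}$ under $\mu^{\otimes\mathcal T_F}$. Therefore
$$\mu^{\otimes\mathcal T_F}(\Xi)\le e^{-(h+2\eta)|F|}.$$

For $p(a)>0$, let $P_a$ be the product over $T\in\mathcal T_F$ of the $X$-marginals of $\lambda(\cdot\mid Q^T=a|_T)$. For an unvisited column $(F,a)$, this is the law of its tuple, also after our conditioning. Moreover,
$$\sum_{a\in A^F}p(a)P_a=|A|^{|F\setminus F^\circ|}\,\mu^{\otimes\mathcal T_F}.$$
By (7), the probability that some good unvisited column of shape $F$ matches $y$ is at most
$$e^{(h+\alpha)|F|}\sum_ap(a)P_a(\Xi)\le e^{(\alpha+\alpha\log|A|-2\eta)|F|}\le e^{-\eta|F|}.$$

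*Visited columns.* Fix a visited column $i$ of shape $F$ with $y\notin B_i$. Condition on the samples of all other columns, and write $\xi_T=\xi_{i,T}$. For $g\in T\in\mathcal T_F$, either $\psi(gy)$ is now constant, or
$$gy\in g'B_i\quad\text{and}\quad\psi(gy)=g'\xi_{T'}\qquad\text{for some }g'\in T'\in\mathcal T_F.$$
In the second case $g'\ne g$, because $y\notin B_i$.

Given a subfamily $\mathcal V\subset\mathcal T_F$, call $g\in T$ *active* if $T\in\mathcal V$ and, in the second case, also $T'\notin\mathcal V\setminus\{T\}$. For a uniformly random $\mathcal V$, every $g\in F^\circ$ is active with probability at least $1/4$. So we may fix $\mathcal V$ with at least $|F|/8$ active elements.

Condition also on the $\xi_T$ with $T\notin\mathcal V$. For $T\in\mathcal V$, the variable
$$V_T=\sum_{g\in T\text{ active}}d(g\xi_T,\psi(gy))\in[0,|T|]$$
now depends only on $\xi_T$. These variables are therefore independent.

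Each summand is either the distance from $g\xi_T$ to a constant, or $d(g\xi_T,g'\xi_T)$ with $g'\ne g$. The law of $\xi_T$ dominates $t\mu_0$, and $\mu_0$ is invariant. By (1), each summand thus has mean at least $t\sigma$. Hence $\mathbb E\sum_TV_T\ge t\sigma|F|/8\ge2\gamma|F|$.

Since $\sum_T|T|^2\le\ell|F|$, Hoeffding's inequality gives
$$\mathbb P(i\text{ matches }y)\le\mathbb P\Big(\sum_TV_T\le\gamma|F|\Big)\le e^{-2\gamma^2|F|/\ell}.$$
Summing over the visited columns and adding the bound for the unvisited ones proves (9).

**Step 5: conclusion.** By (3), (9) and Fubini's theorem, $\mathbb E\sum_F|F|\nu(Z_F)\le2\delta$. Together with (6) and the choice of $\delta$, this lets us fix an outcome for which
$$\Big(1-\sum_{i\text{ good}}m_i\Big)+\sum_F|F|\nu(Z_F)\le\alpha.\tag{10}$$

If $b\in B_i$ and $g,kg$ belong to the same tile of column $i$, then $\psi(kgb)=k\psi(gb)$. The tiles are $(K,\delta)$-invariant. By (7) and (10), the set in (a) has measure at most $2\alpha+\delta<\varepsilon$.

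By (5) and (7), the average of $u(Q(y),\psi(y))$ over a good column is within $2\alpha$ of $\int u(Q(y),x)\,d\lambda$. So the difference in (b) is at most $3\alpha<\varepsilon$.

For (c), note that $Q$ is constant on each level $gB_i$. Write $F_i$ for the shape of $i$. Invariance of $\kappa$ gives
$$\kappa\{Q(y)\ne Q(y')\}\le1-\sum_{i\text{ good}}m_i+\sum_{i\text{ good}}|F_i|\,\kappa\big(B_i\times(Y\setminus B_i)\big).$$
If $i$ is good, $b\in B_i$ and $y'\notin B_i\cup Z_{F_i}$, then $\sum_{g\in F_i}d(\psi(gb),\psi(gy'))>\gamma|F_i|$. Using invariance again, the last sum above is at most
$$\sum_F|F|\nu(Z_F)+\gamma^{-1}\sum_i\sum_{g\in F_i}\int_{gB_i\times Y}d(\psi(y),\psi(y'))\,d\kappa.$$
The levels $gB_i$ are disjoint, so (10) yields (c). ∎

## 5. Proof of Theorem B

Fix dense sequences $(f_j)_{j\ge1}$ in $C(Y,[0,1])$ and $(f'_j)_{j\ge1}$ in $C(X,[0,1])$. For $\lambda\in\mathcal M(Y\times X)$, define
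$$\Delta(\lambda)=\sum_{j\ge1}2^{-j-1}\Big(\inf_u\int|f_j(y)-u(x)|\,d\lambda+\inf_v\int|f'_j(x)-v(y)|\,d\lambda\Big),$$
where $u$ and $v$ range over continuous $[0,1]$-valued functions. Allowing Borel functions gives the same infima.

The function $\Delta$ is upper semicontinuous, and
$$\Delta((1-t)\lambda+t\lambda')\le\Delta(\lambda)+t.\tag{11}$$
It vanishes exactly when the two coordinate $\sigma$-algebras agree modulo $\lambda$, that is, when $\lambda$ is the graph of an isomorphism between its marginals.

Let $O_1,O_2,\dots$ list the members of a countable base of $X$ that meet $X_0$. The sets
$$U_k=\{\lambda:\Delta(\lambda)<1/k,\ \lambda_X(O_j)>0\text{ for all }j\le k\}$$
are open. Their intersection consists of the graphs of isomorphisms onto measures with support $X_0$.

Let $\nu$ be free, ergodic and subcritical. The set $J^+(\nu)$ is nonempty and convex. By affinity of entropy, mixing one of its members with a sufficiently small multiple of any member of $J(\nu)$ keeps it in $J^+(\nu)$.

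**Proposition 5.** *Each $U_k\cap J^+(\nu)$ is dense in $J^+(\nu)$. The same holds with $J^+(\nu)$ replaced by*
$$J^+(\nu;f,s)=\Big\{\lambda\in J^+(\nu):\int f\,d\lambda_X=s\Big\},$$
*provided $f\in C(X)$ and $s$ is interior to the interval $\{\int f\,d\lambda_X:\lambda\in J^+(\nu)\}$.*

*Proof.* We first show that every $\lambda\in J^+(\nu)$ is a limit of measures $\lambda_n\in J(\nu)$ with $\Delta(\lambda_n)\to0$. The set of such limits is closed, so we may assume $\lambda\ge t(\nu\times\mu_0)$ for some $t>0$. Then $h(\nu,Q)<h(\lambda_X)$ for every partition $Q$. When $h_{\rm top}(X)=\infty$, this holds because $h(\mu_0)=\infty$.

Fix a metric on $Y$ and a dense sequence $(\varphi_j)$ in $C(Y\times X,[0,1])$. Let $Q_n:Y\to Y$ be a finite-valued Borel map that moves every point by less than $1/n$. Let $\gamma_n$ be the constant of Lemma 4 for $Q_n$. Let $K_n,\delta_n$ be given by stability for the accuracy $\gamma_n/n$.

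Apply Lemma 4 with $K_n$, with $\varepsilon=\min\{\delta_n,1/n\}$, and with the restrictions of $\varphi_1,\dots,\varphi_n$. This gives a map $\psi_n$. By (a) and stability, there is $\lambda_n\in J(\nu)$ with
$$\int d(\psi_n(y),x)\,d\lambda_n<\gamma_n/n.\tag{12}$$
By (b), (12) and uniform continuity, $\lambda_n\to\lambda$. Also $\int|f'_j(x)-f'_j(\psi_n(y))|\,d\lambda_n\to0$ for every $j$.

Disintegrate $\lambda_n$ over $X$ into measures $\lambda_n^x$ on $Y$, and put
$$\kappa_n=\int\lambda_n^x\times\lambda_n^x\,d(\lambda_n)_X(x).$$
This is an invariant self-joining of $\nu$. By (12), $\int d(\psi_n(y),\psi_n(y'))\,d\kappa_n<2\gamma_n/n$. So (c) gives $\kappa_n\{Q_n(y)\ne Q_n(y')\}\le3/n$. Hence
$$\int\Big|f_j(y)-\int f_j\,d\lambda_n^x\Big|\,d\lambda_n\le\int|f_j(y)-f_j(y')|\,d\kappa_n\longrightarrow0.$$
Thus $\Delta(\lambda_n)\to0$.

Now take any $\lambda\in J^+(\nu)$ and such a sequence $(\lambda_n)$. We move the sequence into $J^+(\nu)$, which is necessary only when $h_{\rm top}(X)<\infty$.

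Let $P$ be a partition of $Y$. The indicators of its atoms are $L^1(\nu)$-limits of functions $f_j$. Since $\Delta(\lambda_n)\to0$, there are partitions $P_n$ of $X$, with the same alphabet as $P$, such that $\lambda_n\{P(y)\ne P_n(x)\}\to0$. Fano's inequality gives $H_{\lambda_n}(P\mid P_n)\to0$. As $P$ was arbitrary,
$$\liminf_nh((\lambda_n)_X)\ge h(\nu).$$
For each fixed $\tau\in(0,1)$, the measure $(1-\tau)\lambda_n+\tau\lambda$ therefore lies in $J^+(\nu)$ for all large $n$. Letting $\tau\to0$ slowly and using (11), we may assume $\lambda_n\in J^+(\nu)$.

After mixing in small multiples of $\nu\times\mu_0$, we may also assume that $(\lambda_n)_X$ has support $X_0$. Then $\lambda_n\in U_k$ for large $n$, which proves the first assertion.

For the second, suppose $\int f\,d\lambda_X=s$. Choose $\lambda_-,\lambda_+\in J^+(\nu)$ whose integrals of $f$ lie strictly below and strictly above $s$. Mix $\lambda_n$ with the appropriate one of these so that the integral becomes exactly $s$. The required weight tends to zero, so (11) finishes the proof. ∎

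Theorem B follows from Baire's theorem in the compact space $\overline{J^+(\nu)}$.

## 6. Proof of Theorem A

For any system $Z$, the ergodic decomposition theorem [V] provides an invariant Borel map $\operatorname{erg}_Z$ from $Z$ to its ergodic measures such that $\operatorname{erg}_Z=\nu$ holds $\nu$-almost everywhere, for every ergodic $\nu$.

Applying (3) to the free part of $\operatorname{erg}_Y^{-1}(\nu)$ gives (2). If (2) holds, then $X_0$ carries a copy of a Bernoulli shift of small positive entropy. That action is free, so (1) holds. The assertion about the kernel is part of Lemma 3.

Assume (1). Lemma 3 gives $h_{\rm top}(X)>0$. Let $Y'$ be as in the definition of almost Borel universality, realized as an invariant Borel subset of $Y=[0,1]^G$. Let $\mathcal E\subset\mathcal M(Y)$ be the Borel set of ergodic measures carried by $Y'$.

**Separating the ergodic measures.** By Theorem B, $X$ carries Bernoulli measures of different entropies. Choose $f\in C(X)$ whose integral is not constant on $\mathcal M(X)$. For each $a<h_{\rm top}(X)$, the interval
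$$I_a=\Big\{\int f\,d\mu:h(\mu)>a\Big\}$$
has nonempty interior, because we may mix a small amount of any invariant measure into a measure of entropy greater than $a$.

Suppose $h_{\rm top}(X)<\infty$, and take $0=a_0<a_1<\cdots$ converging to it. Inductively choose pairwise disjoint Cantor sets $C_n\subset\operatorname{int}I_{a_n}$, $n\ge1$. This is possible because a finite union of Cantor sets is closed and nowhere dense. Inject the Borel set $\{\nu\in\mathcal E:a_{n-1}\le h(\nu)<a_n\}$ into $C_n$ by a Borel map. If $h_{\rm top}(X)=\infty$, inject all of $\mathcal E$ into $\operatorname{int}I_0$.

In both cases we obtain a Borel injection $s:\mathcal E\to\mathbb R$ such that Proposition 5 applies to the nonempty sets $\Lambda_\nu=J^+(\nu;f,s(\nu))$.

**Choosing the joinings.** Let $(V_j)$ be a countable base of $\mathcal M(Y\times X)$. By Lemma 2, the set $\{(\nu,\lambda):\lambda\in\Lambda_\nu\cap V_j\}$ is Borel and has $\sigma$-compact sections over $\nu$. The Arsenin–Kunugui theorem [Ke, Theorem 18.18] says that the projection of such a set is Borel. Thus $\{\nu:\Lambda_\nu\cap V_j\ne\emptyset\}$ is Borel.

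Put $W_0(\nu)=\mathcal M(Y\times X)$. Let $W_k(\nu)$ be the first $V_j$ that meets $\Lambda_\nu$, has diameter less than $1/k$, and has closure contained in $W_{k-1}(\nu)\cap U_k$. Such a set exists by Proposition 5, and its index is a Borel function of $\nu$.

The sets $W_k(\nu)$ shrink to a point $\lambda_\nu\in\overline{\Lambda_\nu}\cap\bigcap_kU_k$, and $\nu\mapsto\lambda_\nu$ is Borel. Each $\lambda_\nu$ is the graph of an isomorphism from $\nu$ onto an ergodic measure $\mu_\nu$ with support $X_0$. Since $\int f\,d\mu_\nu=s(\nu)$, the map $\nu\mapsto\mu_\nu$ is injective.

**Assembling the embedding.** Disintegrations can be chosen jointly Borel in the measure and the point: condition on a refining sequence of partitions with diameters tending to zero, and apply martingale convergence. For $\lambda_\nu$, the disintegrations over both coordinates consist of point masses. So there are Borel maps $p:\mathcal E\times Y\to X$ and $q:\mathcal E\times X\to Y$ such that, for each $\nu$,
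$$x=p(\nu,y)\quad\text{and}\quad y=q(\nu,x)\qquad\lambda_\nu\text{-almost everywhere}.$$

For $y\in Y'$ with $\nu_y:=\operatorname{erg}_Y(y)\in\mathcal E$, put $\phi(y)=p(\nu_y,y)$. Let $Y_1$ be the Borel set of those $y$ for which
$$\phi(gy)=g\phi(y)\ \ (g\in G),\qquad q(\nu_y,\phi(y))=y,\qquad\operatorname{erg}_X(\phi(y))=\mu_{\nu_y}.$$
The invariant set $Y_0=\bigcap_ggY_1$ has full measure for every $\nu\in\mathcal E$, and hence for every invariant probability measure on $Y'$.

On $Y_0$ the map $\phi$ is equivariant. It is injective because $\phi(y)$ determines $\mu_{\nu_y}$, then $\nu_y$, and then $y$. The image of any invariant probability measure is an average of measures $\mu_\nu$, so it has support $X_0$. ∎

## 7. Proof of Corollary C

Say that $X$ has *mean specification* if for every $\varepsilon>0$ there are a finite $K$, a Følner sequence $(F_n)$, and partitions $\mathcal T_n$ of $F_n$ into sets $T$ with $TT^{-1}\subset K$, with the following property. For every $n$ and all points $(x_T)_{T\in\mathcal T_n}$, some $x\in X$ satisfies
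$$\frac1{|F_n|}\sum_{T\in\mathcal T_n}\sum_{g\in T}d(gx,gx_T)<\varepsilon.\tag{13}$$

**Lemma 6.** *Mean specification implies stability.*

*Proof.* Take the data above for $\varepsilon$. Suppose that, for each $k\in K$, the equality $\psi(ky)=k\psi(y)$ fails on a set of measure less than $\varepsilon$.

Choose $c_T\in T$ and put $x_T(y)=c_T^{-1}\psi(c_Ty)$. For $g\in T$ we have $gc_T^{-1}\in K$, so $gx_T(y)=\psi(gy)$ outside a set of measure less than $\varepsilon$. Let $x_n(y)$ be the first point in a fixed dense sequence of $X$ that satisfies (13) for these $x_T(y)$.

Let $\lambda_n$ be the average over $g\in F_n$ of the laws of $(gy,gx_n(y))$. Its first marginal is $\nu$, and $\int d(\psi(y),x)\,d\lambda_n\le2\varepsilon$. Any limit point $\lambda$ belongs to $J(\nu)$. Since the first marginal is fixed, Lusin's theorem applied to $\psi$ shows that the inequality passes to $\lambda$. ∎

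**Part 1.** *Specification* [CL] means that for every $\varepsilon$ there is a finite symmetric $K\ni1_G$ with the following property. Given finite sets $T_1,\dots,T_m$ with $KT_i\cap T_j=\emptyset$ for $i\ne j$, and given points $x_i$, some $x$ satisfies $d(gx,gx_i)\le\varepsilon$ for all $i$ and $g\in T_i$.

A subshift with specification with margin $M$, as in [DWWZ], has this property. Take $K=W^{-1}M^{-1}MW$, where agreement on $W$ forces distance at most $\varepsilon$.

The *approximate product property* of [ZR] asks, for every $\varepsilon$, for $K$ and $\delta$ such that, whenever the $T_i$ are disjoint and $(K,\delta)$-invariant, such tracing is possible outside at most $\varepsilon|T_i|$ points of each $T_i$. Specification implies it, by tracing on the sets $\{g\in T_i:Kg\subset T_i\}$. By (T), it implies mean specification. So Theorem A applies.

It remains to show that specification gives $X_0=X$. Fix $z\in X$ and $\varepsilon>0$, and take the corresponding $K$. Each Følner set $F$ contains a set $V$ with $|V|\ge|F|/|K|$ and $v'\notin Kv$ for distinct $v,v'\in V$. Choose $x$ with $d(vx,z)\le\varepsilon$ for all $v\in V$. Any limit of the empirical measures $|F|^{-1}\sum_{g\in F}\delta_{gx}$ gives mass at least $1/|K|$ to the closed $\varepsilon$-ball about $z$. Hence $z\in X_0$.

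**Part 2.** The group $\mathbb Z^k$ is torsion-free, and positive entropy implies $|X_0|>1$. By Theorem A it suffices to check stability.

*Almost specification* for a homeomorphism allows consecutive orbit segments of a large length $n$ to be $\varepsilon$-traced with $o(n)$ mistakes in each. This gives (13) for intervals partitioned into intervals of a fixed large length. Non-uniform specification for $\mathbb Z^k$ gives (13) in the same way, using a grid of cubes.

A $\mathbb Z^k$-subshift is *block gluing* if any two admissible patterns on rectangular boxes, at distance at least a fixed constant, occur jointly. Partition a large cube into cubes of a fixed large side, and remove a margin of constant width from each. Patterns on the resulting cubes can be glued into rows, the rows into layers, and so on, one coordinate direction at a time. This gives (13).

A $\mathbb Z$-subshift is *$\bar d$-stable* if for every $\varepsilon$ there are $n$ and $\delta$ such that every stationary process whose $n$-blocks are admissible with probability greater than $1-\delta$ is within $\varepsilon$ of $\mathcal M(X)$ in Ornstein's $\bar d$-metric [CKKK].

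Given $\psi$ as in our definition of stability, let $z_j$ be the zeroth symbol of $\psi(j\cdot y)$. For suitable $K$ and $\delta$, the process $z$ agrees with $\psi(y)$ on a long central window with high probability. It therefore has a joining with an $X$-valued stationary process $x$ for which $\mathbb P(z_0\ne x_0)$ is as small as we wish. The relatively independent product over $z$ gives the required element of $J(\nu)$.

**Part 3.** Let $G$ act by automorphisms of a compact metrizable group $X$, with a bi-invariant metric $d$. Suppose that Haar measure $m$ is the image of a Bernoulli shift under an equivariant map $\pi$. We prove mean specification. The first step is a form of almost block independence (compare [RS]).

Given $\varepsilon$, choose $\pi_0$ depending only on the coordinates in a finite set $W$, with $\mathbb E\,d(\pi,\pi_0)<\varepsilon$. Partition a sufficiently invariant set $F$ by (T), with parameters $(W,\varepsilon)$, and call the partition $\mathcal T$. For $\mathbf x\in X^{\mathcal T}$, put
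$$D(\mathbf x)=\min_{x\in X}\frac1{|F|}\sum_{T\in\mathcal T}\sum_{g\in T}d(gx,gx_T).$$

Let $\omega$ be a sample of the Bernoulli shift. Let $\omega_T$ agree with $\omega$ on $T$ and have fresh independent coordinates elsewhere. The points $\pi(\omega_T)$ are then independent and Haar distributed.

If $Wg\subset T$, then $\pi_0(g\omega)=\pi_0(g\omega_T)$, so $\mathbb E\,d(g\pi(\omega),g\pi(\omega_T))<2\varepsilon$. This applies to all but $2\varepsilon|F|$ elements $g\in F$. Hence $\int D\,dm^{\otimes\mathcal T}\le4\varepsilon$.

Since $d$ is bi-invariant and $G$ acts by automorphisms, $D(\mathbf x)\le D(\mathbf x\mathbf u^{-1})+D(\mathbf u)$. Integrating over $\mathbf u$ gives $D(\mathbf x)\le8\varepsilon$ for *every* $\mathbf x$. So $X$ has mean specification. Haar measure has full support, so Theorem A proves the second sentence of part 3.

Now let $G=\mathbb Z^k$, and let $X$ be abelian with positive entropy. We use three known facts:

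* Haar entropy equals topological entropy and is additive in short exact sequences [LSW, S].
* The Pinsker factor of Haar measure is $X/X'$ for a closed invariant subgroup $X'$ [LSW, S].
* If that factor is trivial, Haar measure is Bernoulli [RS].

Let $X'/X''$ be the Pinsker factor of $X'$. By additivity, $X/X''$ has zero entropy, so $X''=X'$. Thus Haar measure on $X'$ is Bernoulli, and $h_{\rm top}(X')=h_{\rm top}(X)>0$.

By the argument above, $X'$ is stable. The kernel of the action on $X'$ is finite, and hence trivial. By Theorem A, $X'$ is almost Borel universal. Since it has the same entropy as $X$, so is $X$.

**Part 4.** We may assume $h_{\rm top}(X)>0$, so that $N$ is finite. The action of $G/N$ on $X_0$ is faithful, and it is stable directly from the definition. Passing from $G$ to $G/N$ multiplies all entropies by $|N|$. We may therefore assume that $N$ is trivial.

Choose a free ergodic $\nu$ of entropy $a$. Use a Bernoulli shift if $a>0$, and [DHZ, Theorem 6.1] if $a=0$. If $h(\mu)\ge a$, then affinity gives $\nu\times\mu\in\overline{J^+(\nu)}$. By Theorem B, $\mu$ is a limit of measures isomorphic to $\nu$. ∎

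## References

[A] T. Austin, *Bernoullicity of unique equilibrium measures and differentiability of the pressure*, arXiv:2611.37709.

[B] D. Burguet, *Topological and almost Borel universality for systems with the weak specification property*, Ergodic Theory Dynam. Systems 40 (2020).

[BKS] R. Burton, M. Keane, J. Serafin, *Residuality of dynamical morphisms*, Colloq. Math. 84/85 (2000).

[CKKK] M. E. Can, J. Konieczny, M. Kupsa, D. Kwietniak, *Minimal and proximal examples of $\bar d$-stable and $\bar d$-approachable shift spaces*, arXiv:2308.13967.

[CL] N.-P. Chung, H. Li, *Homoclinic groups, IE groups, and expansive algebraic actions*, Invent. Math. 199 (2015).

[CM] N. Chandgotia, T. Meyerovitch, *Borel subsystems and ergodic universality for compact $\mathbb Z^d$-systems via specification and beyond*, Proc. London Math. Soc. 123 (2021).

[DHZ] T. Downarowicz, D. Huczek, G. Zhang, *Tilings of amenable groups*, J. Reine Angew. Math. 747 (2019).

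[DWWZ] T. Downarowicz, B. Weiss, M. Więcek, G. Zhang, *Universality of $G$-subshifts with specification*, arXiv:2504.13307.

[H] M. Hochman, *Isomorphism and embedding of Borel systems on full sets*, Acta Appl. Math. 126 (2013).

[Ke] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[Ki] J. Kieffer, *A generalized Shannon–McMillan theorem for the action of an amenable group on a probability space*, Ann. Probab. 3 (1975).

[KL] D. Kerr, H. Li, *Ergodic Theory: Independence and Dichotomies*, Springer, 2016.

[KOR] D. Kwietniak, P. Oprocha, M. Rams, *On entropy of dynamical systems with almost specification*, arXiv:1411.1989.

[Kr] W. Krieger, *On entropy and generators of measure-preserving transformations*, Trans. Amer. Math. Soc. 149 (1970).

[LCZ] Y. Liu, E. Chen, X. Zhou, *Katok's intermediate entropy conjecture for amenable group actions*, arXiv:2608.10889.

[LSW] D. Lind, K. Schmidt, T. Ward, *Mahler measure and entropy for commuting automorphisms of compact groups*, Invent. Math. 101 (1990).

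[OW] D. Ornstein, B. Weiss, *Entropy and isomorphism theorems for actions of amenable groups*, J. Analyse Math. 48 (1987).

[QS] A. Quas, T. Soo, *Ergodic universality of some topological dynamical systems*, Trans. Amer. Math. Soc. 368 (2016).

[RS] D. Rudolph, K. Schmidt, *Almost block independence and Bernoullicity of $\mathbb Z^d$-actions by automorphisms of compact abelian groups*, Invent. Math. 120 (1995).

[S] K. Schmidt, *Dynamical Systems of Algebraic Origin*, Birkhäuser, 1995.

[V] V. S. Varadarajan, *Groups of automorphisms of Borel spaces*, Trans. Amer. Math. Soc. 109 (1963).

[ZR] W. Zhang, X. Ren, *Ergodic measures of intermediate entropies for amenable group actions with an approximate product property*, arXiv:2610.09949.
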